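\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S^{n-1}}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}
\newcommand{\Lap}{\mathcal L}
\newcommand{\En}{\mathcal E}
\newcommand{\Cos}{\mathcal C}
\newcommand{\Haus}{\mathcal H}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\sca}[2]{\langle #1,#2\rangle}
\newcommand{\nr}[1]{\Vert #1\Vert}

\begin{document}

\title[Recovering convex bodies from the areas of their shadows]{Recovering convex bodies from the areas of their shadows: the optimal H\"older exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Aleksandrov, an origin-symmetric convex body in $\R^n$ is determined by its brightness function, which records the areas of its shadows. Bourgain and Lindenstrauss proved that the body is a H\"older function of these data, with an exponent of order $n^{-2}$. We find the optimal exponents for all $n\geq3$. When bodies are compared in the Hausdorff distance and brightness functions in $L^p$, the exponent is $\frac{p}{(p+1)(n-1)}$. For $p=\infty$ it is $\frac1{n-1}$, with a logarithmic factor in the upper bound. For the volume of the symmetric difference and $p=\infty$, it is $\frac2n$. One step of the proof resembles a truncation argument used by Letrouit and M\'erigot for sliced-Wasserstein distances.
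\end{abstract}

\maketitle

\section{Introduction}

Geometric tomography asks what can be learned about a body from its sections or its projections \cite{gardner}. One of its basic objects is the \emph{brightness function} $b_K$ of a convex body $K\subset\R^n$, whose value at $\theta\in\Sph$ is the $(n-1)$-dimensional volume of the orthogonal projection of $K$ onto $\theta^\perp$. It is the support function of the projection body of $K$. Cauchy's formula expresses it through the surface area measure $S_K$ and the cosine transform $\Cos$:
\[
b_K=\tfrac12\,\Cos S_K,\qquad\text{where}\quad \Cos\sigma(x)=\int_{\Sph}|\sca xv|\dd\sigma(v).
\]
Aleksandrov's projection theorem \cite{aleksandrov} says that $K\mapsto b_K$ is injective on origin-symmetric convex bodies. Its quantitative versions are the source of the error bounds for reconstruction algorithms \cite{gkm}. They are stated on the classes
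\[
\K_R=\{K\subset\R^n\text{ convex body}\mid K=-K,\ B(0,1/R)\subseteq K\subseteq B(0,R)\},\qquad R\geq 1,
\]
equipped with the Hausdorff distance $d_H(K,L)=\nr{h_K-h_L}_{L^\infty}$. Here $h_K$ is the support function of $K$, and $L^p$ norms refer to the uniform probability measure on $\Sph$. The map $K\mapsto b_K$ is Lipschitz on $\K_R$, and the problem is to find the modulus of continuity of its inverse.

In the plane, $b_K$ is twice the support function of $K$ rotated by a right angle, so the inverse is Lipschitz too. This is no longer true for $n\geq3$, see \cite{goodey}. A H\"older estimate was proved by Campi \cite{campi} for $n=3$, and by Bourgain and Lindenstrauss in every dimension.

\begin{theorem}[Bourgain, Lindenstrauss \cite{bl}]\label{t:bl}
Let $n\geq3$, $R\geq1$ and $0<\alpha<\frac2{n(n+4)}$. There is $C=C(n,R,\alpha)$ such that $d_H(K,L)\leq C\nr{b_K-b_L}_{L^\infty}^\alpha$ for all $K,L\in\K_R$.
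\end{theorem}

The proof has two steps. One first inverts the cosine transform, which controls $S_K-S_L$ in a weak norm, and then applies a stability theorem for Minkowski's problem. Each step costs a power of order $1/n$. Hug and Schneider \cite{hs} extended the method to other transforms. Kiderlen \cite{kiderlen} improved the first step by using the Sobolev regularity of support functions, and B\"or\"oczky, Machado and Ramos \cite{bmr} obtained a sharp form of the second. The product of the two exponents is still of order $n^{-2}$. To our knowledge, no better order was known, and the optimal exponent was not known for any $n\geq3$. We show that the two losses do not accumulate.

\begin{theorem}[Informal]
Let $n\geq3$. On $\K_R$, the best H\"older exponent of the map $b_K\mapsto K$, from $L^p$ to the Hausdorff distance, is $\frac p{(p+1)(n-1)}$ for $1\leq p<\infty$. For $p=\infty$, the supremum of the admissible exponents is $\frac1{n-1}$. If bodies are compared by the volume of their symmetric difference and $p=\infty$, the best exponent is $\frac2n$.
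\end{theorem}

The next two subsections give the precise statements, and the third describes the method.

\subsection{Stability in the Hausdorff distance}

\begin{theorem}\label{t:hausdorff}
Let $n\geq3$ and $R\geq1$. There is $C=C(n,R)$ such that, for every $p\in[1,\infty)$,
\begin{equation}\label{e:main}
\forall K,L\in\K_R,\qquad d_H(K,L)\leq C\,p\,\nr{b_K-b_L}_{L^p}^{\frac{p}{(p+1)(n-1)}}.
\end{equation}
In particular, if $\nr{b_K-b_L}_{L^\infty}\leq\delta$ with $\delta\in(0,1/e]$, then
\begin{equation}\label{e:mainsup}
d_H(K,L)\leq C\,\delta^{\frac1{n-1}}\log(1/\delta).
\end{equation}
\end{theorem}

One passes from \eqref{e:main} to \eqref{e:mainsup} by taking $p=\log(1/\delta)$. In $\R^3$, the exponent is $1/2$ for uniform errors and $1/3$ for mean-square errors. None of these exponents can be increased.

\begin{proposition}\label{p:edge}
Let $n\geq3$. There are $c,C>0$ and, for all small $\varepsilon>0$, bodies $K,L\in\K_3$ such that
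\[
d_H(K,L)\geq c\,\varepsilon\qquad\text{and}\qquad\nr{b_K-b_L}_{L^p}\leq C\varepsilon^{(n-1)(1+\frac1p)}\quad\text{for all }p\in[1,\infty].
\]
\end{proposition}

For $p=\infty$ it is enough to cut two opposite corners off a cube. For finite $p$ we round an edge in two different ways, so that the difference is essentially visible only when one looks along the edge. We do not know whether the logarithm in \eqref{e:mainsup} can be removed.

\subsection{Stability in volume}
In these examples the two bodies differ on a very small set. The exponent improves when the error is measured by the volume $|K\triangle L|$ of the symmetric difference.

\begin{theorem}\label{t:volume}
Let $n\geq3$ and $R\geq1$. There is $C=C(n,R)$ such that
\[
\forall K,L\in\K_R,\qquad|K\triangle L|\leq C\nr{b_K-b_L}_{L^\infty}^{2/n}.
\]
\end{theorem}

This exponent is optimal already among bodies of revolution.

\begin{proposition}\label{p:cone}
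Let $n\geq3$. There are $c,C>0$ and, for all small $\varepsilon>0$, bodies $K,L\in\K_3$ such that $|K\triangle L|\geq c\,\varepsilon$ and $\nr{b_K-b_L}_{L^\infty}\leq C\varepsilon^{n/2}$.
\end{proposition}

\subsection{Stability via truncation}
A related truncation appears in the work of Letrouit and M\'erigot \cite{lm} on measures with bounded moments. To compare the Wasserstein distance with its sliced version, they cut a test function off at a large radius. They invert the Radon transform on the bounded part, keeping track of the size of its support, and they pay for the rest with the tail of the measures. This refines arguments of \cite{bobkov,cfmw}. In their counterexample at the critical moment, they also spread a measure on the sphere along rays, with density $t^{-2}$ in the case of the first moment. The projections of the resulting measure are governed by a cosine transform.

Our argument has analogues of these two ideas. The measure $t^{-2}\mathrm dt\otimes\sigma$ gives mass at most $\eta|\sigma|(U)$ to the part of the cone over $U\subseteq\Sph$ that lies beyond the radius $1/\eta$. Truncating at this radius leads to the following estimate.

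\begin{proposition}\label{p:trunc}
Let $n\geq3$, $R\geq1$, $p\in[1,\infty]$ and $\beta=\frac{n-1}p$. Let $M,M'\in\K_R$, let $U\subseteq\Sph$ be a Borel set and let $r>0$. Assume that
\[
h_M=h_{M'}\ \text{ on }\Sph\setminus U,\qquad S_M(U)\leq r,\qquad S_{M'}(U)\leq r.
\]
Then, for every finite even signed measure $\sigma$ on $\Sph$, every $\eta>0$ and every $q\in[\frac12,1+\beta]$,
\[
\Big|\int(h_{M'}-h_M)\dd\sigma\Big|\leq C\eta\,|\sigma|(U)+C\nr{\Cos\sigma}_{L^p}\,\eta^{-\beta}\big(r\eta^{2-n}\big)^q,
\]
where $C$ depends only on $n$ and $R$.
\end{proposition}

Both terms get smaller when the bodies differ on a smaller part of their boundary. To exploit this, we join $K$ to $L$ by the path $S_{K_s}=(1-s)S_K+sS_L$. The velocity of the path is the integral of a Green function against $\sigma=S_L-S_K$. We write this Green function as a sum, over dyadic $r$, of terms $(h_{M'}-h_M)/r$ to which Proposition~\ref{p:trunc} applies.

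Several tools are borrowed from other settings. The Fourier approach to projections is developed in \cite{krz}. We smooth support functions with the logarithmic Laplace transform, whose gradient was used as a change of variables by Klartag \cite{klartag} and whose self-concordance was studied by Bubeck and Eldan \cite{be}. Our count of ellipsoids is an analytic form of the cap coverings of \cite{barany,afm}. Lemma~\ref{l:wulff} is a contact-set argument of Aleksandrov--Bakelman--Pucci type. Lemma~\ref{l:obstacle} is a discrete partial balayage \cite{gs}, which replaces the Calder\'on--Zygmund decomposition as in \cite{oss}. The spectral gap in the appendix is due to Kolesnikov and Milman \cite{km}.

\subsection*{Conventions}
From now on $n\geq3$. The constants $c,C>0$ depend only on $n$ and $R$, and $C_k$ may also depend on $k$. They never depend on $p$ or on the number of facets of a polytope. Recall that $S_M(U)$ is the area of the set of points of $\partial M$ that have an outer normal in $U$. We refer to \cite{schneider} for the Brunn--Minkowski inequality, Minkowski's existence and uniqueness theorem, and the monotonicity of the mixed volume $M\mapsto\int h_K\dd S_M$.

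\section{Proofs for the truncation estimate}

\subsection{Smoothing support functions}
For $M\in\K_R$ and $y,z\in\R^n$, set
\[
\Lambda_M(y)=\log\int_Me^{\sca xy}\dd x,\qquad H_M(y)=\sca y{\nabla\Lambda_M(y)},\qquad|z|_{M,y}^2=\nabla^2\Lambda_M(y)(z,z).
\]
The functions $\Lambda_M$ and $H_M$ are smooth and even, and $\nabla\Lambda_M$ takes its values in $M$.

\begin{lemma}\label{l:laplace}
For all $y,z,z_1,\dots,z_k\in\R^n$, the following hold.
\begin{enumerate}
\item[(i)] $h_M(y)-n\leq H_M(y)\leq h_M(y)$ and $|y|_{M,y}\leq C$.
\item[(ii)] $|\nabla^k\Lambda_M(y)(z_1,\dots,z_k)|\leq C_k|z_1|_{M,y}\cdots|z_k|_{M,y}$ for $k\geq2$.
\item[(iii)] $\sca{x-\nabla\Lambda_M(y)}z^2\leq2^{n+2}e^{(h_M(y)-\sca xy)/2}\,|z|_{M,y}^2$ for every $x\in M$.
\item[(iv)] $c|z|/(1+|y|)\leq|z|_{M,y}\leq R|z|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ be a random vector with density proportional to $e^{\sca\cdot y}\mathbf 1_M$. The derivatives of $\Lambda_M$ at $y$ are the cumulants of $X$. In particular, $\nabla\Lambda_M(y)$ is its mean and $\nabla^2\Lambda_M(y)$ its covariance. Since $X$ is log-concave, Borell's lemma \cite{borell} gives $(\mathbb E|\ell(X)|^k)^{1/k}\leq C_k\mathbb E|\ell(X)|$ for every affine function $\ell$. Fix $x_*\in M$ with $\sca{x_*}y=h_M(y)$.

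(i) The vector field $(x-x_*)e^{\sca xy}$ has nonnegative flux through $\partial M$, so $n+\mathbb E\sca{X-x_*}y\geq0$. The nonnegative variable $h_M(y)-\sca Xy$ thus has mean at most $n$. By Borell's lemma its variance is bounded.

(ii) A cumulant of order $k\geq2$ is a linear combination of products of centered moments. It remains to apply H\"older's inequality and Borell's lemma.

(iii) The density of $X'=(X+x)/2$ is at most $2^ne^{(h_M(y)-\sca xy)/2}$ times that of $X$. Hence $\mathbb E\sca{X'-\mathbb EX}z^2$ is at most this factor times $|z|_{M,y}^2$. We conclude by Jensen's inequality, since $\mathbb EX'-\mathbb EX=(x-\mathbb EX)/2$.

(iv) The upper bound follows from $|X|\leq R$. Let $t=1/(1+|y|)$. The set $x_*+t(M-x_*)\subseteq M$ contains a ball of radius $t/R$, and $h_M(y)-\sca xy\leq2R$ on it. Some point $x$ of this ball satisfies $|\sca{x-\mathbb EX}z|\geq t|z|/R$, and (iii) gives the lower bound.
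\end{proof}

\subsection{Proof of Proposition \ref{p:trunc}}
Let $W$ be the convex hull of $M\cup M'$. Then $W\in\K_R$, and $h_W=h_M=h_{M'}$ outside $U$. Since $M$ and $M'$ play the same role, it is enough to bound $|\int F\dd\sigma|$ for $F=h_W-h_M\geq0$.

\medskip
\emph{Step 1: the truncated test function.} Let $\Phi=H_W-H_M$. By Lemma~\ref{l:laplace}(i), $|\Phi-F|\leq n$ on $\R^n$. Fix a smooth function $\Theta$ with $\Theta(s)=0$ for $s\leq3n$ and $\Theta(s)=s$ for $s\geq3n+1$. Fix also a smooth nonincreasing function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
g(y)=\chi(\eta|y|)\Big(\sca y{\nabla(\Theta\circ\Phi)(y)}-\Theta(\Phi(y))\Big).
\]
This function is smooth and even. On its support $\Phi\geq3n$, hence $F\geq2n$ and $2n/R\leq|y|\leq2/\eta$. For $v\in\Sph$, an integration by parts gives
\[
F_\eta(v):=\int_0^\infty g(tv)\frac{\mathrm dt}{t^2}=\int_0^\infty\chi(\eta t)\frac{\mathrm d}{\mathrm dt}\Big(\frac{\Theta(\Phi(tv))}t\Big)\dd t=\int_{1/\eta}^{2/\eta}\frac{\Theta(\Phi(tv))}t\,\eta|\chi'(\eta t)|\dd t.
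\]
The weight $\eta|\chi'(\eta t)|$ has integral one. Since $\Phi\geq-n$, we have $|\Theta(\Phi(tv))-tF(v)|\leq C$, and therefore $|F_\eta(v)-F(v)|\leq C\eta$. If $v\notin U$, then $F(v)=0$ and $\Phi(tv)\leq n$, so that $F_\eta(v)=0$. This gives the tail estimate
\begin{equation}\label{e:tail}
\Big|\int(F-F_\eta)\dd\sigma\Big|\leq C\eta\,|\sigma|(U).
\end{equation}
Let $\hat g(x)=(2\pi)^{-n}\int g(y)e^{-i\sca xy}\dd y$. As $g$ is even and $g(0)=0$, we can write $g(y)=\int\hat g(x)(\cos\sca xy-1)\dd x$. Using $\int_0^\infty(1-\cos ts)\,t^{-2}\dd t=\frac\pi2|s|$ and Fubini's theorem, we get
\begin{equation}\label{e:fourier}
\int F_\eta\dd\sigma=-\frac\pi2\int_{\R^n}\hat g(x)\,\Cos\sigma(x)\dd x.
\end{equation}

\medskip
\emph{Step 2: derivatives of $g$.} Let $\Sigma=\nabla^2(\Lambda_M+\Lambda_W)$ and $|z|_y^2=\Sigma(y)(z,z)$. We claim that
\begin{equation}\label{e:symbol}
|\nabla^kg(y)(z,\dots,z)|\leq C_k|z|_y^k\qquad\text{for all }k\geq0.
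\end{equation}
Since $\sca y{\nabla H_M(y)}=H_M(y)+|y|_{M,y}^2$, we have
\[
g(y)=\chi(\eta|y|)\Big(\Theta'(\Phi)\big(|y|_{W,y}^2-|y|_{M,y}^2\big)+\Phi\,\Theta'(\Phi)-\Theta(\Phi)\Big).
\]
The factor $\chi(\eta|y|)$ satisfies the bounds \eqref{e:symbol} on $\{|y|\geq2n/R\}$, by Lemma~\ref{l:laplace}(iv). The functions $|y|_{M,y}^2$ and $|y|_{W,y}^2$ satisfy them by (i) and (ii). The functions $\Theta'(s)$ and $s\Theta'(s)-\Theta(s)$ are bounded, and locally constant outside $[3n,3n+1]$. It therefore remains to bound the derivatives of $\Phi$ of order $k\geq1$ at points where $\Phi\leq3n+1$. For $k\geq2$ we use (i), (ii) and
\[
\nabla^kH_M(y)(z,\dots,z)=\nabla^{k+1}\Lambda_M(y)(y,z,\dots,z)+k\nabla^k\Lambda_M(y)(z,\dots,z).
\]
For $k=1$, the same formula leaves the term $\sca{\nabla\Lambda_W(y)-\nabla\Lambda_M(y)}z$. We apply (iii) to the body $W$ and the point $x=\nabla\Lambda_M(y)\in M\subseteq W$, for which $h_W(y)-\sca xy\leq\Phi(y)+n$. This gives
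\begin{equation}\label{e:gradPhi}
|\sca{\nabla\Phi(y)}z|\leq C|z|_y\qquad\text{whenever }\Phi(y)\leq3n+1,
\end{equation}
and \eqref{e:symbol} follows.

\medskip
\emph{Step 3: a partition of unity.} By Lemma~\ref{l:laplace}(ii) with $k=3$, we have $\big|\frac{\mathrm d}{\mathrm dt}\log|\xi|_{y+tz}\big|\leq C|z|_{y+tz}$ for $\xi\neq0$. We integrate this first for $\xi=z$ and then for general $\xi$. We find $c_1>0$ such that
\[
\tfrac12|\xi|_y\leq|\xi|_{y'}\leq2|\xi|_y\qquad\text{for all }y'\in E_y:=\{y+z\mid|z|_y\leq c_1\}.
\]
Decreasing $c_1$, and using \eqref{e:gradPhi} and Lemma~\ref{l:laplace}(iv), we may also assume that
\begin{equation}\label{e:ellipsoid}
\Phi(y')\geq3n-1\quad\text{and}\quad|y|/2\leq|y'|\leq2|y|\qquad\text{for }y\in\spt g,\ y'\in E_y.
\end{equation}
Choose a maximal family of points $y_j\in\spt g$ such that the ellipsoids $E_j=E_{y_j}$, shrunk by a factor $10$ about their centers, are disjoint. This family is finite. By the comparison of norms above, the $E_j$ shrunk by a factor $2$ cover $\spt g$, and no point belongs to more than $C$ of the $E_j$. The usual partition of unity for a slowly varying metric \cite[Section~1.4]{hormander} and \eqref{e:symbol} then give $g=\sum_jg_j$, where $g_j$ is supported in $E_j$ and $|\nabla^kg_j(z,\dots,z)|\leq C_k|z|_{y_j}^k$.

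Set $\Sigma_j=\Sigma(y_j)$, $D_j=(\det\Sigma_j)^{1/2}$ and $\ell_j=\nr{\Sigma_j}_{\mathrm{op}}^{1/2}\leq C$. After an affine change of variables, $g_j$ is supported in a fixed ball and has bounded derivatives. Hence
\[
|\hat g_j(x)|\leq CD_j^{-1}\big(1+|\Sigma_j^{-1/2}x|\big)^{-n-2}.
\]
The function $\gamma_j(\theta)=\int_0^\infty|\hat g_j(t\theta)|\,t^n\dd t$ on $\Sph$ therefore satisfies $\nr{\gamma_j}_{L^1}\leq C\ell_j$ and $\nr{\gamma_j}_{L^\infty}\leq C\ell_j^{n+1}/D_j$. Since $\Cos\sigma$ is $1$-homogeneous, \eqref{e:fourier} and H\"older's inequality yield
\begin{equation}\label{e:sumbumps}
\Big|\int F_\eta\dd\sigma\Big|\leq C\nr{\Cos\sigma}_{L^p}\sum_j\ell_j\Big(\frac{\ell_j^n}{D_j}\Big)^{1/p}.
\end{equation}

\medskip
\emph{Step 4: counting the ellipsoids.} For $\lambda\in2^{\mathbb Z}$, let $J_\lambda=\{j\mid\lambda\leq|y_j|<2\lambda\}$. This set is empty unless $c\leq\lambda\leq2/\eta$. We claim that
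\begin{equation}\label{e:three}
D_j\geq c\,\ell_j\lambda^{1-n}\ \ (j\in J_\lambda),\qquad\sum_{j\in J_\lambda}\frac{\ell_j^2}{D_j}\leq C\lambda^{n-1},\qquad\sum_{j\in J_\lambda}D_j\leq\frac{Cr}\lambda.
\end{equation}
The first bound holds because the eigenvalues of $\Sigma_j$ are at least $c\lambda^{-2}$, by Lemma~\ref{l:laplace}(iv).

The volume of $E_j$ is a constant times $1/D_j$. So the second sum is at most $C\int_{|y|\leq4\lambda}\operatorname{tr}\Sigma(y)\dd y$. This is at most $C\lambda^{n-1}$ by the divergence theorem, since $|\nabla(\Lambda_M+\Lambda_W)|\leq2R$.

In the same way, the third sum is at most $C\int_E\det\Sigma(y)\dd y$, where $E=\bigcup_{j\in J_\lambda}E_j$. The map $T=\frac12\nabla(\Lambda_M+\Lambda_W)$ is injective, so this integral equals $2^n|T(E)|$. Let $y\in E$ and $x=T(y)$. The point $x$ belongs to $N=\frac12(M+W)\subseteq W$, and $\sca xy\geq h_N(y)-n$. Its gauge with respect to $N$ thus satisfies
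\begin{equation}\label{e:layer}
1-C/\lambda\leq\nr x_N\leq1.
\end{equation}
By \eqref{e:ellipsoid} we also have $\sca xy=H_M(y)+\frac12\Phi(y)>h_M(y)$, so $x\notin M$. If $v$ is an outer unit normal of $M$ at $x/\nr x_M$, then $h_W(v)\geq\sca xv>h_M(v)$, and hence $v\in U$. Thus $x/\nr x_M$ lies in a fixed subset of $\partial M$ of area at most $r$, and $x/|x|$ lies in a fixed subset of $\Sph$ of measure at most $Cr$. Together with \eqref{e:layer}, this gives $|T(E)|\leq Cr/\lambda$ in polar coordinates, which proves \eqref{e:three}.

Set $X=r\lambda^{n-2}$. The first and third bounds in \eqref{e:three} give $\sum_{J_\lambda}\ell_j\leq CX$. The second and third give $\sum_{J_\lambda}\ell_j\leq CX^{1/2}$, by the Cauchy--Schwarz inequality. As $\ell_j\leq C$ and $0\leq\beta\leq n-1$,
\[
\sum_{j\in J_\lambda}\ell_j\Big(\frac{\ell_j^n}{D_j}\Big)^{1/p}\leq C\lambda^\beta\sum_{j\in J_\lambda}\ell_j^{1+\beta}\leq C\lambda^\beta\min\big(X^{1+\beta},X^{1/2}\big)\leq C\lambda^\beta(r\lambda^{n-2})^q.
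\]
The exponent $\beta+q(n-2)$ of $\lambda$ is at least $\frac12$. The sum over dyadic $\lambda\leq2/\eta$ is therefore at most $C\eta^{-\beta}(r\eta^{2-n})^q$. With \eqref{e:tail} and \eqref{e:sumbumps}, this proves the proposition.\qed

\section{Proofs for stability in the Hausdorff distance and in volume}

\subsection{Linearizing Minkowski's problem}\label{s:linear}
Let $K\in\K_R$ be a polytope and let $V\subset\Sph$ be the set of its facet normals. For $v\in V$, let $F_v$ be the corresponding facet, $A_v$ its area, and $h_v=h_K(v)$. The weights $\nu_v=h_vA_v/(n|K|)$ define a probability measure $\nu$ on $V$, and $cS_K\leq\nu\leq CS_K$. We write $\nr\cdot_s$ for the norm of $L^s(\nu)$. For $f:V\to(-1,\infty)$, set
\[
K[f]=\{x\in\R^n\mid\sca xv\leq h_v(1+f_v)\text{ for all }v\in V\},\qquad a_v(f)=\frac{S_{K[f]}(\{v\})}{A_v}.
\]
If $a_v(f)>0$, then $h_{K[f]}(v)=h_v(1+f_v)$. The volume of a polytope is a $C^1$ function of the heights of its defining hyperplanes, and its partial derivatives are the facet areas \cite[Section~7.5]{schneider}. Thus
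\begin{equation}\label{e:volume}
\frac{|K[f]|}{|K|}=\int(1+f)\,a(f)\dd\nu,\qquad\frac\partial{\partial f_v}\frac{|K[f]|}{|K|}=n\,\nu_v\,a_v(f).
\end{equation}
Let $\alpha_{vw}$ be the angle between $v$ and $w$, and define
\[
c_{vw}=\frac{h_vh_w\,\Haus^{n-2}(F_v\cap F_w)}{n|K|\sin\alpha_{vw}},\qquad(\Lap f)_v=\frac1{\nu_v}\sum_{w\in V}c_{vw}(f_w-f_v),\qquad\A=\Lap+(n-1),
\]
with $c_{vw}=0$ for $w=\pm v$. The operator $\Lap$ is a Markov generator. It is self-adjoint on $L^2(\nu)$ and preserves even functions. The following lemma is proved in the appendix.

\begin{lemma}\label{l:inverse}
The map $f\mapsto a(f)$ is $C^1$ near $0$, and its differential at $0$ is $\A$. The operator $\A$ is invertible on even functions, and $\nr f_s\leq C\nr{\A f}_s$ for even $f$ and $s\in\{1,2,\infty\}$.
\end{lemma}

\subsection{Decomposing solutions of the linearized problem}
We first show that few facets disappear under a perturbation $k$ such that $\A k$ is bounded.

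\begin{lemma}\label{l:wulff}
Let $k$ be even, with $\nr k_\infty\leq\frac12$ and $\nr{\A k}_\infty\leq1$. Set $Q=\nr{\A k}_2^2$. Then:
\begin{enumerate}
\item[(i)] $h_{K[k]}(v)=h_v(1+k_v)$ for all $v\in V$ outside a set of $\nu$-measure at most $CQ$.
\item[(ii)] If $M=K[k]$ or $M=\frac12(K+K[k])$, then $S_M(U)\leq C(\nu(U)+Q)$ for every Borel set $U\subseteq\Sph$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g=\A k$ and $t\in[0,1]$. Suppose that $a_v(tk)>0$. For $\lambda\in[0,1]$, the facet of $K[\lambda tk]$ with normal $v$ contains the Minkowski combination, with weights $1-\lambda$ and $\lambda$, of the corresponding facets of $K$ and $K[tk]$. By the Brunn--Minkowski inequality,
\[
a_v(\lambda tk)^{\frac1{n-1}}\geq1-\lambda+\lambda\,a_v(tk)^{\frac1{n-1}}.
\]
Differentiating at $\lambda=0$ gives $a_v(tk)\leq(1+\frac{tg_v}{n-1})^{n-1}\leq\exp(tg_v)$. This bound is also true when $a_v(tk)=0$. As $|g|\leq1$, we obtain
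\[
e_t:=1+tg+g^2-a(tk)\geq0.
\]
We now compute $|K[tk]|/|K|$ from each of the two formulas in \eqref{e:volume}. Since $\int g\dd\nu=(n-1)\int k\dd\nu$, and $\nr k_2^2\leq CQ$ by Lemma~\ref{l:inverse}, the results are
\[
1+nt\int k\dd\nu-\int(1+tk)e_t\dd\nu+O(Q)\quad\text{and}\quad1+nt\int k\dd\nu-n\int_0^t\!\!\int ke_s\dd\nu\dd s+O(Q).
\]
It follows that $\int e_t\dd\nu\leq CQ+n\int_0^t\int e_s\dd\nu\dd s$, and Gr\"onwall's lemma gives $\int e_1\dd\nu\leq CQ$. Since $e_1\geq\frac34$ wherever $a(k)=0$, this proves (i).

Write $a=a(k)$. As $a\leq3$, (ii) holds for $M=K[k]$. We have shown that $\int|a-1-g|\dd\nu\leq CQ$, and this implies $\int(a-1)^2\dd\nu\leq CQ$. Let $M=\frac12(K+K[k])$. Then $M\subseteq K[k/2]$, so the monotonicity of mixed volumes gives
\[
\frac1{n|K|}\int_{\Sph}h_K\dd S_M\leq\int a(k/2)\dd\nu\leq\int\Big(1+\frac g2\Big)\dd\nu+Q.
\]
On the other hand, $S_M(\{v\})\geq A_v\sqrt{a_v}$ by the Brunn--Minkowski inequality, and $\sqrt a\geq1+\frac12(a-1)-\frac12(a-1)^2$. Therefore
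\[
\frac1{n|K|}\int_{\Sph\setminus U}h_K\dd S_M\geq\int_{V\setminus U}\sqrt a\dd\nu\geq\int_{V\setminus U}\Big(1+\frac g2\Big)\dd\nu-CQ.
\]
Subtracting these two inequalities and using $h_K\geq1/R$, we get (ii).
\end{proof}

If $\A f$ is only bounded in $L^1(\nu)$, we can return to this situation by changing $f$ on a small set.

\begin{lemma}\label{l:obstacle}
Let $f$ be even with $\nr{\A f}_1\leq1$, and let $r>0$. There is an even function $k$ such that
\[
\nu(\{k\neq f\})\leq Cr,\qquad\nr{\A k}_\infty\leq C/r,\qquad\nr{\A k}_1\leq C.
\]
\end{lemma}

\begin{proof}
Let $k$ minimize the strictly convex functional $\frac12\int k\,(1-\Lap)k\dd\nu+\frac1r\nr{f-k}_1$. By uniqueness, $k$ is even. Set $u=f-k$. The optimality condition reads $(1-\Lap)k=\xi/r$, where $|\xi|\leq1$ and $\xi=\operatorname{sgn}u$ on $\{u\neq0\}$.

Let $\zeta=\operatorname{sgn}\xi$. Each $\zeta_v$ is a subgradient of the absolute value at $u_v$. Hence $\zeta_vu_v\geq0$ and $(\zeta_v-\zeta_w)(u_v-u_w)\geq0$, so that $\int\zeta\,(1-\Lap)u\dd\nu\geq0$. Using Lemma~\ref{l:inverse}, we deduce that
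\[
\frac{\nu(\{u\neq0\})}r\leq\frac{\nr\xi_1}r=\int\zeta\,(1-\Lap)k\dd\nu\leq\nr{(1-\Lap)f}_1=\nr{nf-\A f}_1\leq C.
\]
The bounds on $\A k=nk-\xi/r$ follow, because $(1-\Lap)^{-1}$ is a contraction on $L^1(\nu)$ and on $L^\infty(\nu)$.
\end{proof}

\begin{proposition}\label{p:decomp}
Let $f$ be even. Assume either that $\nr{\A f}_1\leq1$, and set $r_j=2^{-j}$, or that $\nr{\A f}_\infty\leq1$, and set $r_j=4^{-j}$. Then there are finitely many bodies $M_j,M_j'\in\K_{2R}$ and Borel sets $U_j\subseteq\Sph$, $0\leq j\leq J$, such that
\[
h_Kf=C_0\sum_{j=0}^J2^j\big(h_{M_j}-h_{M_j'}\big)\quad\text{on }V,
\]
$h_{M_j}=h_{M_j'}$ on $\Sph\setminus U_j$, and $(S_K+S_{M_j}+S_{M_j'})(U_j)\leq Cr_j$. The constant $C_0$ depends only on $n$ and $R$.
\end{proposition}

\begin{proof}
In the first case, let $f_j$ be given by Lemma~\ref{l:obstacle} with $r=2^{-j}$. In the second case, let $f_j=f$. By Lemma~\ref{l:inverse}, if $C_0$ is large enough, then $k_j=2^{-j}f_j/C_0$ satisfies the assumptions of Lemma~\ref{l:wulff}. Moreover, $\nr{\A k_j}_2^2\leq\nr{\A k_j}_1\nr{\A k_j}_\infty\leq Cr_j$.

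Set $M_j=K[k_j]$ and $\varphi_j=C_02^j(h_{M_j}-h_K)$. By Lemma~\ref{l:wulff}(i), $\varphi_j=h_Kf$ on $V\setminus Y_j$ for some $Y_j\subseteq V$ with $\nu(Y_j)\leq Cr_j$. Since $V$ is finite and all $\nu_v$ are positive, $Y_J$ is empty for large $J$. Let $M_0'=K$ and $U_0=\Sph$. For $j\geq1$, let
\[
M_j'=\tfrac12(K+M_{j-1}),\qquad U_j=(\Sph\setminus V)\cup Y_j\cup Y_{j-1}.
\]
Then $C_02^j(h_{M_j}-h_{M_j'})=\varphi_j-\varphi_{j-1}$, which vanishes outside $U_j$, and the sum telescopes to $\varphi_J$. The bound on the measures of $U_j$ follows from Lemma~\ref{l:wulff}(ii).
\end{proof}

\subsection{Proof of Theorems \ref{t:hausdorff} and \ref{t:volume}}
All the quantities in the two statements are continuous for the Hausdorff distance. After doubling $R$, we may therefore assume that $K$ and $L$ are polytopes. Let $p\in[1,\infty]$, $\beta=\frac{n-1}p$, $\sigma=S_L-S_K$ and $\delta=\nr{b_K-b_L}_{L^p}=\frac12\nr{\Cos\sigma}_{L^p}$. By Aleksandrov's theorem we may assume that $\delta>0$.

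For $s\in[0,1]$, Minkowski's theorem provides a unique origin-symmetric polytope $K_s$ with $S_{K_s}=S_K+s\sigma$. Its brightness function $(1-s)b_K+sb_L$ lies between two positive constants. So does the product of any $n-1$ semi-axes of its John ellipsoid, and hence so does each semi-axis. Enlarging $R$ again, we have $K_s\in\K_R$ for all $s$. By compactness and uniqueness, $s\mapsto K_s$ is continuous on $[0,1]$.

The polytopes $K_s$ with $0<s<1$ have a common set $V$ of facet normals. Fix such an $s$, and use the notation of Section~\ref{s:linear} for $K_s$. By Lemma~\ref{l:inverse}, the inverse function theorem and uniqueness in Minkowski's theorem, $s\mapsto h_{K_s}|_V$ is $C^1$. Its derivative is $h_{K_s}u$, where $u$ is the even solution of $A_v(\A u)_v=\sigma(\{v\})$. For every even $f$, self-adjointness gives
\begin{equation}\label{e:duality}
\int u\,\A f\dd\nu=\int f\,\A u\dd\nu=\frac1{n|K_s|}\int h_{K_s}f\dd\sigma.
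\end{equation}
Note that $|\sigma|\leq\Gamma S_{K_s}$, where $\Gamma=1/\min(s,1-s)$. Define
\[
\Omega(r)=\inf\Big\{\Gamma r\eta+\delta\,\eta^{-\beta}(r\eta^{2-n})^q\ \Big|\ \eta>0,\ \tfrac12\leq q\leq1+\beta\Big\}.
\]
We decompose $h_{K_s}f$ in \eqref{e:duality} by Proposition~\ref{p:decomp}, and apply Proposition~\ref{p:trunc} to each term. Since $\A f$ can be any even function, we obtain
\begin{equation}\label{e:velocity}
\nr u_\infty\leq C\sum_{j\geq0}2^j\,\Omega(2^{-j}),\qquad\nr u_1\leq C\sum_{j\geq0}2^j\,\Omega(4^{-j}).
\end{equation}

\medskip
\emph{The Hausdorff distance.} Let $p<\infty$ and $\varepsilon=\delta^{\frac1{n-1+\beta}}=\delta^{\frac p{(p+1)(n-1)}}$. Write $r=\varrho\,\varepsilon^{n-2}$, $\eta=t\varepsilon$ and $m=\beta+q(n-2)$. The expression that defines $\Omega(r)$ becomes $r\varepsilon\,(\Gamma t+\varrho^{q-1}t^{-m})$. Taking $t=(\varrho^{q-1}/\Gamma)^{1/(m+1)}$, we find
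\[
\Omega(r)\leq2r\varepsilon\,\Gamma^{\frac m{m+1}}\varrho^{\frac{q-1}{m+1}}.
\]
We use $q=1+\beta$ if $\varrho\leq1$, and $q=\frac12$ otherwise. In both cases $m+1\leq n^2$, so
\[
\Omega(r)\leq2r\varepsilon\,\Gamma^{1-1/n^2}\min\big(\varrho^{\beta/n^2},\varrho^{-1/(2n^2)}\big).
\]
As $r$ runs through the powers of $2$, the sum of these minima is at most $C/\beta\leq Cp$. Hence $\nr u_\infty\leq Cp\,\varepsilon\,\Gamma^{1-1/n^2}$, and the right-hand side is integrable in $s$ over $(0,1)$. It follows that $|h_{K_s}-h_{K_{s'}}|\leq Cp\,\varepsilon$ on $V$, for all $s,s'\in(0,1)$. Since $V$ is the set of facet normals of both polytopes, each is contained in the dilate of the other by $1+Cp\,\varepsilon$. Thus $d_H(K_s,K_{s'})\leq Cp\,\varepsilon$. Letting $s\to0$ and $s'\to1$ proves Theorem~\ref{t:hausdorff}.

\medskip
\emph{The volume.} Let $p=\infty$, so that $\beta=0$. Taking $q=\frac12$ and $\eta^{n/2}=\delta/(\Gamma\sqrt r)$ gives $\Omega(r)\leq2\,\Gamma^{1-2/n}\delta^{2/n}r^{1-1/n}$. Since $n\geq3$, the second series in \eqref{e:velocity} converges, and $\nr u_1\leq C\,\Gamma^{1-2/n}\delta^{2/n}$.

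For small $t$ we have $K_{s+t}=K_s[f]$ with $f=tu+o(t)$. Both $K_s$ and $K_{s+t}$ lie between $K_s[\min(f,0)]$ and $K_s[\max(f,0)]$. By \eqref{e:volume},
\[
|K_s\triangle K_{s+t}|\leq n|K_s|\,\nr u_1|t|+o(t),
\]
locally uniformly in $s\in(0,1)$. The triangle inequality for the symmetric difference now gives $|K\triangle L|\leq C\delta^{2/n}\int_0^1\Gamma^{1-2/n}\dd s$, which proves Theorem~\ref{t:volume}.\qed

\section{Proofs for the optimality of the exponents}

In both constructions we match finitely many moments. Fix an $(n+2)$-dimensional Euclidean space of smooth even functions with compact support in $\{0<|t|<1\}$. Let $\mathcal S$ be a sphere centered at $0$ in this space, small enough that $|\xi|,|\xi'|,|\xi''|\leq\frac12$ for $\xi\in\mathcal S$. By the Borsuk--Ulam theorem, every continuous map $\mathcal S\to\R^{n+1}$ takes the same value at some pair $\pm\xi$.

\subsection{Proof of Proposition \ref{p:edge}}
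Let $\varphi_\pm(t)=\frac32+t^2\pm\xi(t)$ on $[-1,1]$. These functions are even and convex, with values in $[1,3]$. Let $\kappa_\pm$ be the image of $\varphi_\pm^{n-2}\,\mathrm dt$ under $\varphi_\pm'$. We choose $\xi\in\mathcal S$ so that the moments of order $0,\dots,n$ of $\kappa=\kappa_+-\kappa_-$ vanish.

Let $\phi$ be the convolution of the absolute value with a smooth even probability density on $\R$ that is positive exactly on $(-\frac12,\frac12)$. For $\omega\in\R^{n-2}$, let $\psi(\omega)=1-\phi(|\omega|)$. The function $\psi$ is smooth and concave. It satisfies $\psi(\omega)\leq1-|\omega|$, with equality for $|\omega|\geq\frac12$, and $\psi\geq\frac12$ on $\{|\omega|\leq\frac12\}$. The map $-\nabla\psi$ is a diffeomorphism from $\{|\omega|<\frac12\}$ onto the open unit ball. The function $\mathcal J=\det(-\nabla^2\psi)$ is smooth on $\R^{n-2}$ and supported in $\{|\omega|\leq\frac12\}$. Define
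\begin{gather*}
G_\pm(t,z)=\max_{|\omega|\leq1}\big(\sca z\omega+\varepsilon\varphi_\pm(t)\psi(\omega)\big),\\
K_\pm=\big\{(t,z,s)\in[-1,1]\times\R^{n-2}\times\R\ \big|\ |s|+G_\pm(t,z)\leq1\big\}.
\end{gather*}
The functions $G_\pm$ are even, convex and uniformly Lipschitz, and $|z|\leq G_\pm\leq\max(|z|,\varepsilon\varphi_\pm)$. Hence $K_\pm\in\K_3$ for small $\varepsilon$. Since $G_+(t,0)-G_-(t,0)=2\varepsilon\psi(0)\xi(t)$, we have $d_H(K_+,K_-)\geq c\,\varepsilon$.

Write $\theta=(\theta_1,\theta',\theta_n)\in\Sph$ with $\theta'\in\R^{n-2}$. The faces $t=\pm1$ are the same for the two bodies. By Cauchy's formula, the rest of the boundary contributes
\[
\int_{|t|\leq1,\,|z|\leq1}\big|\theta_n+\theta_1\partial_tG_\pm+\sca{\theta'}{\nabla_zG_\pm}\big|\dd t\dd z
\]
to $b_{K_\pm}(\theta)$. On the region $|z|>\varepsilon\varphi_\pm(t)$ we have $G_\pm=|z|$. The integral over this region depends on $\varphi_\pm$ only through $\int\varphi_\pm^{n-2}\dd t$, so it is the same for both signs. On the remaining region we substitute $z=-\varepsilon\varphi_\pm(t)\nabla\psi(\omega)$, which gives $\nabla G_\pm=(\varepsilon\varphi_\pm'(t)\psi(\omega),\omega)$. Thus
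\[
(b_{K_+}-b_{K_-})(\theta)=\varepsilon^{n-2}\iint\big|\theta_n+\sca{\theta'}\omega+\varepsilon\theta_1a\,\psi(\omega)\big|\dd\kappa(a)\,\mathcal J(\omega)\dd\omega.
\]
As $\kappa$ has zero mass, this is at most $C\varepsilon^{n-1}$ in absolute value.

Now suppose that $\varrho=|(\theta',\theta_n)|>0$, and set
\[
\ell(\omega)=\frac{\theta_n+\sca{\theta'}\omega}{\varrho\,\psi(\omega)},\qquad\Psi(\tau)=\int_{|\omega|\leq1/2}|\ell(\omega)+\tau|\,\psi(\omega)\mathcal J(\omega)\dd\omega.
\]
Then $(b_{K_+}-b_{K_-})(\theta)=\varepsilon^{n-2}\varrho\int\Psi(\varepsilon\theta_1a/\varrho)\dd\kappa(a)$. At a zero of $\ell$ we have $\theta'\neq0$ and $\nabla\ell=\theta'/(\varrho\psi)\neq0$. By compactness, $|\nabla\ell|\geq c$ on $\{|\omega|\leq\frac12,\ |\ell|\leq2c\}$, uniformly in the unit vector $(\theta',\theta_n)/\varrho$. The distribution $\Psi''$ is twice the image under $-\ell$ of the smooth compactly supported density $\psi\mathcal J$. It follows that $\Psi$ is smooth on $[-c,c]$, with derivatives bounded uniformly in $\theta$. For $\varrho\geq C\varepsilon$, Taylor's formula and the moment conditions give the bound $C\varepsilon^{n-2}\varrho\,(\varepsilon/\varrho)^{n+1}$. Altogether,
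\[
|b_{K_+}-b_{K_-}|(\theta)\leq C\varepsilon^{n-1}\min\big(1,(\varepsilon/\varrho)^n\big).
\]
The integral of this minimum over $\Sph$ is at most $C\varepsilon^{n-1}$. The $L^p$ bound follows for all $p\in[1,\infty]$.\qed

\subsection{Proof of Proposition \ref{p:cone}}
This time, let $\varphi_\pm(t)=2-|t|-\varepsilon(t^2\pm\xi(t))$. These functions are even and concave, so the bodies
\[
K_\pm=\{(t,z)\in[-1,1]\times\R^{n-1}\mid|z|\leq\varphi_\pm(t)\}
\]
belong to $\K_3$ for small $\varepsilon$. Uniformly in $\xi\in\mathcal S$, we have $|K_+\triangle K_-|\geq c\,\varepsilon$. Let $\kappa_\pm$ be the image of $\varphi_\pm^{n-2}\mathbf 1_{(0,1)}\,\mathrm dt$ under $-\varphi_\pm'$. For each $\varepsilon$, we choose $\xi\in\mathcal S$ so that the moments of order $0,\dots,n$ of $\kappa=\kappa_+-\kappa_-$ vanish. The measure $\kappa$ has bounded total variation and is supported in $I=[1-3\varepsilon,1+3\varepsilon]$. For $\theta=(\theta_1,\theta')\in\Sph$, Cauchy's formula gives
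\[
(b_{K_+}-b_{K_-})(\theta)=\int_I\Big(\int_{\mathbb S^{n-2}}|a\theta_1+\sca{\theta'}\omega|\dd\Haus^{n-2}(\omega)\Big)\dd\kappa(a).
\]
If $|\theta_1|\geq2|\theta'|$, the inner integral is linear in $a\in I$, and the difference vanishes. Otherwise the inner integral is $|\theta'|\,\Psi(a\theta_1/|\theta'|)$, where $\Psi(\tau)=\int_{\mathbb S^{n-2}}|\tau+\omega_1|\dd\Haus^{n-2}(\omega)$. The second derivative of $\Psi$ is a multiple of $(1-\tau^2)^{(n-4)/2}\mathbf 1_{|\tau|<1}$. Hence $\Psi$ is of class $C^{k,\alpha}$ with $k+\alpha=n/2$ and $\alpha\in\{\frac12,1\}$. On $I$, the inner integral is therefore within $C\varepsilon^{n/2}$ of a polynomial of degree $k\leq n$. The moment conditions give $|b_{K_+}-b_{K_-}|\leq C\varepsilon^{n/2}$.\qed

\appendix

\section{Invertibility of the linearized Minkowski problem}

We prove Lemma~\ref{l:inverse}, keeping the notation of Section~\ref{s:linear}. We use the following $L^\gamma$-Brunn--Minkowski inequality. Its local form is due to Kolesnikov and Milman \cite{km}, and the passage to the global form to Chen, Huang, Li and Liu \cite{chll} and to Putterman \cite{putterman}.

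\begin{theorem}[\cite{km,chll,putterman}]\label{t:km}
There is $\gamma=\gamma(n)\in(0,1)$ such that, for all origin-symmetric convex bodies $K_+,K_-\subset\R^n$, the set
\[
\Big\{x\in\R^n\ \Big|\ \sca xv\leq\Big(\frac{h_{K_+}(v)^\gamma+h_{K_-}(v)^\gamma}2\Big)^{1/\gamma}\text{ for all }v\in\Sph\Big\}
\]
has volume at least $(|K_+|\,|K_-|)^{1/2}$.
\end{theorem}

\begin{proof}[Proof of Lemma \ref{l:inverse}]
\emph{The differential.} This computation is classical. For $f$ near $0$, the facet of $K[f]$ with normal $v$ is a translate of
\[
\{z\in v^\perp\mid\sca zw\leq h_w(1+f_w)-h_v(1+f_v)\cos\alpha_{vw}\text{ for all }w\in V\setminus\{\pm v\}\}.
\]
At $f=0$, no two of these constraints define the same half-space of $v^\perp$. Indeed, one facet inequality of $K$ would otherwise be a positive combination of two others. Near $f=0$ we can thus keep a single constraint for each normal direction in $v^\perp$. The formula for the derivative of the volume, applied in $v^\perp$, shows that $a_v$ is $C^1$. It also gives $\partial a_v/\partial f_w(0)=c_{vw}/\nu_v$ for $w\neq v$, because the projection of $w$ onto $v^\perp$ has length $\sin\alpha_{vw}$. Finally, $a(t\mathbf 1)=(1+t)^{n-1}$ determines the diagonal entries. The differential is therefore $\A$.

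\medskip
\emph{A spectral gap.} Let $\En(f)=-\int f\Lap f\dd\nu=\sum_{\{v,w\}}c_{vw}(f_v-f_w)^2$. Let $f$ be even with $\int f\dd\nu=0$, and let $K_\pm=K[(1\pm\gamma tf)^{1/\gamma}-1]$ for small $t$. The set in Theorem~\ref{t:km} is contained in $K$, so $|K_+|\,|K_-|\leq|K|^2$. On the other hand, \eqref{e:volume} gives
\[
\frac{|K_\pm|}{|K|}=1+\frac{nt^2}2\Big((1-\gamma)\nr f_2^2+\int f\A f\dd\nu\Big)+o(t^2).
\]
Hence
\begin{equation}\label{e:gap}
\En(f)\geq(n-\gamma)\nr f_2^2\qquad\text{for even $f$ with zero mean}.
\end{equation}

\medskip
\emph{A Sobolev inequality.} We claim that every $f:V\to\R$ satisfies
\begin{equation}\label{e:sobolev}
\nr f_{2n/(n-1)}^2\leq C\big(\En(f)+\nr f_2^2\big).
\end{equation}
Let $P_v$ be the convex hull of $F_v$ and the origin, so that $|P_v|=\nu_v|K|$. Let $y_v=v/h_v$ and $s_{vw}=\Haus^{n-1}(P_v\cap P_w)$. If $s_{vw}>0$, the outer normal of $P_v$ on this wall is $e_{vw}=(y_w-y_v)/|y_w-y_v|$. The distance from the origin to the affine hull of $F_v\cap F_w$ is then $h_vh_w|y_v-y_w|/\sin\alpha_{vw}$, so
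\[
s_{vw}=\frac{n|K|}{n-1}\,c_{vw}\,|y_v-y_w|.
\]
The constant vector field $f_v^2y_v$ has zero flux through $\partial P_v$. Summing over $v$, we get
\[
\sum_{\{v,w\}}s_{vw}\sca{f_w^2y_w-f_v^2y_v}{e_{vw}}=\sum_vf_v^2\frac{A_v}{h_v}\leq C\nr f_2^2.
\]
Set $I=\sum_{\{v,w\}}s_{vw}|f_v^2-f_w^2|$. Since $2(f_w^2y_w-f_v^2y_v)=(f_v^2+f_w^2)(y_w-y_v)+(f_w^2-f_v^2)(y_v+y_w)$ and $|y_v|\leq R$, it follows that
\[
\sum_{\{v,w\}}s_{vw}|y_v-y_w|(f_v^2+f_w^2)\leq C\big(I+\nr f_2^2\big).
\]
The Cauchy--Schwarz inequality now gives $I^2\leq C\En(f)(I+\nr f_2^2)$, so $I\leq C(\En(f)+\nr f_2^2)$. The function $\sum_vf_v^2\mathbf 1_{P_v}$ has total variation $I+\sum_vf_v^2A_v$ on $\R^n$. The embedding of $BV(\R^n)$ into $L^{n/(n-1)}(\R^n)$ therefore yields \eqref{e:sobolev}.

\medskip
\emph{Conclusion.} For a symmetric Markov semigroup, the inequality \eqref{e:sobolev} implies $\nr{e^\Lap f}_\infty\leq C\nr f_2$, with a constant that depends only on $n$ and on the constant in \eqref{e:sobolev}; see \cite[Section~2.4]{davies}. Let $f$ be even with zero mean. We combine this bound with \eqref{e:gap} for $t\geq1$, and use that $e^{t\Lap}$ is a contraction for $t\leq1$. This gives
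\[
\nr{e^{t\Lap}f}_s\leq Ce^{-(n-\gamma)t}\nr f_s\qquad\text{for }t\geq0,\ s\in\{2,\infty\}.
\]
Since $\gamma<1$, the integral $-\int_0^\infty e^{(n-1)t}e^{t\Lap}\dd t$ converges on such functions and inverts $\A$. On constants, $\A$ is multiplication by $n-1$. Hence $\A^{-1}$ has norm at most $C$ on the even functions of $L^2(\nu)$ and of $L^\infty(\nu)$. The bound in $L^1(\nu)$ follows by self-adjointness.
\end{proof}

\end{document}
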